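\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Bs}{\mathsf{B}}
\newcommand{\dv}{\operatorname{div}}
\allowdisplaybreaks

\begin{document}

\title[Extension problem and maximal functions]{Extension problem and maximal functions:\\ Heisenberg type groups and rank one spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the centered Hardy--Littlewood maximal operator is of weak type $(1,1)$, with one absolute constant, on all groups of Heisenberg type, all Damek--Ricci spaces and all symmetric spaces of rank one. The bounds previously available for Heisenberg groups, hyperbolic spaces and spheres grow with the dimension. The proof regards averages over balls as solutions of a hyperbolic extension problem and compares them with solutions of the heat equation.
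\end{abstract}

\maketitle

\section{Introduction and main results}

As part of a program on harmonic analysis in high dimensions, E. M. Stein and J.-O. Str\"omberg studied the least constant $C(X)$ in the inequality
\begin{equation}\label{weak}
\lambda\,|\{Mf>\lambda\}|\le C(X)\|f\|_1,\qquad
Mf(x)=\sup_{r>0}\frac1{|B(x,r)|}\int_{B(x,r)}|f|,
\end{equation}
for $X=\R^n$. They obtained $C(\R^n)=O(n)$ and asked whether the dimension can be removed, see \cite{SS}. Recently D. Spector and C. B. Stockdale \cite{SpSt} reached $O(\sqrt n\log n)$. The answer to such a question depends on the geometry. The constants are unbounded for cubes \cite{Aldaz}, and the general bound $O(n\log n)$ for Ahlfors regular spaces is sharp \cite{NT}.

The same problem has been studied on the classical non-Euclidean spaces. For the sphere $S^n$, P. M. Knopf \cite{Knopf} proved the bound $O(n^{3/2})$, which H.-Q. Li \cite{LiS} lowered to $O(n)$. For Heisenberg groups, J. Zienkiewicz \cite{Z} found dimension-free $L^p$ estimates when $p>1$, whereas at $p=1$ one has the bound $O(n)$ of Li \cite{LiH}, extended to groups of Heisenberg type by Li and B. Qian \cite{LQ}. On spaces of exponential growth even the finiteness of $C(X)$ is not obvious. It is due to Str\"omberg \cite{Str} for symmetric spaces and to J.-P. Anker, E. Damek and C. Yacoub \cite{ADY} for Damek--Ricci spaces. For real hyperbolic spaces Li and N. Lohou\'e \cite{LL} obtained $O(n\log n)$. We know of no better estimates for these spaces.

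The usual way to such estimates is to dominate the average over a ball by a heat, Poisson or resolvent kernel. This costs a power of $n$, because a ball carries its mass in a much thinner shell than those kernels do. In the present paper we compare equations instead of kernels.

The point of view resembles that of the extension problem of \cite{CS,ST}, in the form given to it by J. E. Gal\'e, P. J. Miana and P. R. Stinga \cite{GMS}. They describe a nonlocal function of a generator $A$ through the local equation
\begin{equation}\label{ext}
u''(z)+\tfrac{1-2\sigma}{z}\,u'(z)=-Au(z),
\end{equation}
with $z$ complex. They verify the equation on scalar kernels, transfer it to operators by integration, and pass between a wave and a heat description of its solution. For $A=\Delta$ on $\R^n$, $z=ir$ and $1-2\sigma=n-1$, equation \eqref{ext} is the Euler--Poisson--Darboux equation of spherical means. These values lie outside the range treated in \cite{GMS}. In a suitable variable the equation becomes a damped wave equation whose damping does not depend on $n$, and this form persists in all the geometries above.

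Our result concerns the following spaces, of topological dimension $n$.
\begin{itemize}
\item[(I)] Groups of Heisenberg type, with Haar measure and the Kor\'anyi distance. We allow the degenerate case $\R^n$.
\item[(II)] Damek--Ricci spaces and real hyperbolic spaces. This class contains all noncompact symmetric spaces of rank one.
\item[(III)] Compact symmetric spaces of rank one, that is, spheres and projective spaces.
\end{itemize}

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for every space $X$ in the classes {\rm(I)}, {\rm(II)} and {\rm(III)},
$$
|\{Mf>\lambda\}|\le\frac C\lambda\,\|f\|_1,\qquad f\in L^1(X),\ \lambda>0.
$$
\end{theorem}

\begin{corollary}\label{CC}
The same holds on the Heisenberg groups with the Carnot--Carath\'eodory distance.
\end{corollary}

\begin{remark}
By interpolation, $\|M\|_{L^p\to L^p}\le Cp/(p-1)$ on all these spaces. The flat case of Theorem \ref{main} is proved together with the others, and it serves to treat radii below $2n^{-2}$ in (II) and (III). It gives no control of large balls in these spaces, nor of Kor\'anyi balls at any scale.
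\end{remark}

The proof has two parts. First, a nonlinear energy estimate for the damped wave equation shows that the set of pairs (center, radius) where the averages of $f$ exceed $1$ has capacity at most $C\|f\|_1$ for the \emph{heat} equation. Second, this capacity must be shown to control the measure of the set of centers. For general symmetric Markov operators this step is false, as Ornstein's example \cite{Orn} shows. What we use is that a ball is covered by two slightly larger balls whose centers are moved in opposite directions. We move the centers by random isometries which push a conditioned Brownian path forwards or backwards along its own drift, and this spreads them into a measure of bounded energy. The idea of perturbing such a drift in its own direction is due to R. Eldan and J. R. Lee \cite{EL}, see also \cite{Lehec}, who used it for Gaussian anti-concentration. We also use the localization theorem of A. Naor and T. Tao \cite{NT}.

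Section \ref{Section:Spaces} contains the geometric facts that we need and the proof of Corollary \ref{CC}. The first part of the argument is in Section \ref{Section:Extension} and the second in Sections \ref{Section:Paths} and \ref{Section:Energy}. They are combined in Section \ref{Section:Proof}. A computation for the compact spaces is postponed to an appendix.

All constants $C,C_0,C_1$ are absolute, and $C$ need not be the same at each occurrence. We write $\bar r=\min(r,1)$.

\section{The spaces and related results}\label{Section:Spaces}

Up to scaling, our list contains finitely many spaces of each dimension. Each has $C(X)<\infty$, by the doubling property or by \cite{Str,ADY}. \emph{We may therefore assume that $n$ exceeds any given absolute constant.}

\subsection{The Green coordinate}
Let $\nabla$ be the gradient (horizontal in case (I)), $\Delta=\dv\nabla$ and $P_s=e^{s\Delta/2}$. Put $\Theta(r)=\frac d{dr}|B(x,r)|$ and $\varpi(x,y)=|\nabla_xd(x,y)|^2$. We recall the standard formulas, see \cite{Kaplan,ADY,Helgason}.

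In case (I), $X=\R^{n-\nu}\times\R^\nu$ with product
$$(z,t)(z',t')=(z+z',t+t'+\tfrac12[z,z']),\qquad |[z,z']|\le|z||z'|,$$
and $d(x,y)^4=|z|^4+16|t|^2$ for $y^{-1}x=(z,t)$. With $Q=n+\nu$, the function $\Theta$ is a multiple of $r^{Q-1}$, the function $d^{2-Q}$ is harmonic off the diagonal, and $\varpi=|z|^2/d^2$. Since $\R^{n-\nu}$ is a Clifford module, $\nu\le C\log n$.

In cases (II) and (III), $\varpi=1$. We scale the metric so that $\Theta$ is a multiple of $\sinh^{n-1}r\cosh^\nu r$ with $0\le\nu<n$, or of $\sin^{n-1}r\cos^\nu r$ with $\nu\in\{0,1,3,7\}$, respectively. The sectional curvatures then lie in $[-4,0]$ or $[1,4]$. The radial part of $\Delta$ is $\partial_r^2+\mu\partial_r$, where $\mu=\Theta_r/\Theta$.

Let $r_*=\infty$ in cases (I) and (II), and let $r_*\le\pi/2$ be the zero of $\mu$ in case (III). Define an increasing bijection $\ell:(0,r_*)\to\R$ and a function $a$ by
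$$
e^{-\ell(r)}=\int_r^{r_*}\frac{ds}{\Theta(s)},\qquad a=\frac{dr}{d\ell}=\Theta e^{-\ell}.
$$
We regard $a$ as a function of $\ell$, with derivatives $a',a''$, and we also write $\ell$ for $\ell(d(x,y))$. In all cases, for $0<d<r_*$,
\begin{equation}\label{green}
\Delta e^{-\ell}=0,\qquad|\nabla\ell|^2=\varpi/a^2,\qquad\Theta\,dr=a^2e^\ell\,d\ell .
\end{equation}

\begin{lemma}\label{Lem:a}
Let $r_0=n^{-2}$. Let $r_1=1$ in case {\rm(I)}, let $r_1\ge1$ be arbitrary in case {\rm(II)}, and let $r_1\in(1,r_*)$ be suitably chosen in case {\rm(III)}. Put $J=[\ell(r_0),\ell(r_1)]$.
\begin{itemize}
\item[(i)] There is $\delta:J\to[0,1/200]$ with $\int_J\delta^2\le C$ and $|a'|+|a''|\le\delta a$ on $J$. The mean of $(1-\varpi)^2$ over any spherical shell is at most $C/|J|$.
\item[(ii)] For $\rho\in J$ and $\ell\in\R$ we have $a(\ell)\le Ce^{(\ell-\rho)_+/200}a(\rho)$.
\item[(iii)] We have $a\ge\bar r/(Cn)$ for $r_0\le r\le r_1$, and $a\le Cr/n$ for $r_0\le r\le1$.
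\item[(iv)] In case {\rm(III)}, $|B(x,r_1-n^{-1/2})|\ge|X|/C$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (I), $a=r/(Q-2)$, $a'=a/(Q-2)$ and $|J|=2(Q-2)\log n$. Take $\delta=2/(Q-2)$. On a shell, $\varpi^2$ has the beta distribution with parameters $(n-\nu)/4$ and $\nu/2$, or equals $1$ if $\nu=0$. So the mean of $(1-\varpi)^2$ is at most $Cn^{-2}\log^2n$.

In the Riemannian cases put $\epsilon=\mu a-1$. Then
\begin{equation}\label{ader}
a'/a=\epsilon,\qquad a''/a=\epsilon^2+\mu a\epsilon+a^2\mu_r .
\end{equation}
In case (II), $\mu=(n-1)\coth r+\nu\tanh r$ is comparable to $n/\bar r$. Also $0\le-\mu_r\le\gamma\mu^2$, with the decreasing function $\gamma=((n-1)\cosh^2r)^{-1}$. Integration by parts gives
$$e^{-\ell}=\frac1{\mu\Theta}+\int_r^\infty\frac{|\mu_r|}{\mu^2\Theta},$$
whence $0\le\epsilon\le2\gamma$ for all $r>0$. We take $\delta=C\gamma$ and note that $\int_J\gamma^2\,d\ell\le\int_{r_0}^\infty\gamma^2\mu\,dr\le Cn^{-1}\log n$. Case (III) is done in the Appendix.
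\end{proof}

Call a radius \emph{admissible} if $2r_0\le r\le r_1-n^{-1/2}$.

\begin{lemma}\label{Lem:reduction}
It suffices to prove Theorem \ref{main} with the supremum in \eqref{weak} restricted to admissible radii.
\end{lemma}

\begin{proof}
The localization theorem of \cite{NT} implies the following. If $|B(x,(1+1/n)r)|\le e^2|B(x,r)|$ for all $x$ and $r$, then $C(X)\le C(1+\sup_rC_r)$, where $C_r$ is the weak type constant for radii in $[r,nr]$. This applies in case (I), where by dilation we may take $r=1/(2n)$.

In cases (II) and (III), the exponential chart of $B(o,2/n)$ distorts distances by a factor $1+O(n^{-2})$. Let $M_0$ be the maximal operator for radii at most $2r_0$. The result for $\R^n$, which belongs to case (I), gives
$$\lambda|\{M_0f>\lambda\}\cap B(o,1/n)|\le C\int_{B(o,1/n+2r_0)}|f|.$$
We integrate in $o$ and use that these two balls have comparable volumes. Large radii are covered by letting $r_1\to\infty$ in case (II), and by Lemma \ref{Lem:a}(iv) in case (III).
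\end{proof}

\subsection{The heat semigroup}
Brownian motion will mean the diffusion with semigroup $P_s$.

\begin{lemma}\label{Lem:heat}
There is $C_1\ge1$ such that the following hold for $0<s\le s_0:=1/(C_1n)$.
\begin{itemize}
\item[(i)] With probability at least $7/8$, Brownian motion stays within distance $\sqrt{C_1ns}$ of its starting point up to time $s$.
\item[(ii)] If $0\le h\le1$ and $h\ne0$, then $s|\nabla\log P_sh|^2\le C\log(1/P_sh)$.
\item[(iii)] For every vector field $V\in L^2$ and every $\Lambda\ge1$,
$$\sqrt s\,\|P_s\dv V\|_2\le\Lambda\,\big\|P_s|V|\big\|_2+C\Lambda^{-1}\|V\|_2.$$
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows by optional stopping, since $\Delta d^4\le Cnd^2$ for $d\le1$.

Part (ii) follows from the reverse logarithmic Sobolev inequality
$$sP_sh\,|\nabla\log P_sh|^2\le C\big(P_s(h\log h)-P_sh\log P_sh\big).$$
This holds for $s\le1/n$ when $\operatorname{Ric}\ge-4n$, see \cite[Section 5.5]{BGL}. By \cite{BB} it also holds under the generalized curvature condition $CD(0,\rho_2,\kappa,\infty)$, with $C$ a multiple of $1+2\kappa/\rho_2$. Groups of Heisenberg type satisfy this condition with $\rho_2=(n-\nu)/4$ and $\kappa=\nu$, see \cite{BG}.

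For (iii), fix $y$ and a unit (horizontal) vector $e$ at $y$. Let $\Xi(x)$ be $\sqrt s$ times the derivative at $y$, along $e$, of the logarithm of the heat kernel. Then $\sqrt s\langle e,\nabla P_s\phi(y)\rangle=P_s(\Xi\phi)(y)$. Applying (ii) to indicators of bounded subsets of $\{\pm\Xi>\Lambda\}$ we get $P_s\one_{\{|\Xi|>\Lambda\}}(y)\le2e^{-\Lambda^2/C}$. Hence
$$\sqrt s\,|\nabla P_s\phi|\le\Lambda P_s|\phi|+C\Lambda^{-1}(P_s\phi^2)^{1/2},$$
and (iii) follows by duality.
\end{proof}

\subsection{Opposite displacements}
In cases (I) and (II) the space is a Lie group $G$, acting on itself on the left. In case (III), let $G$ be the isometry group. For a (horizontal) vector $p$ at $y$, let $\kappa(y,p)$ be the right invariant field, respectively the infinitesimal transvection at $y$, which equals $p$ at $y$. We view it as an element of the Lie algebra of $G$. The map $\kappa$ is smooth, $G$-equivariant and linear in $p$.

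We say that $(x^+,x^-)$ is a \emph{$\tau$-pair at $x$} if $x^\pm=g_1^\pm x$, where
$$(g_t^\pm)^{-1}\dot g_t^\pm=\pm\kappa(y_t,p_t),\qquad g_0^\pm=\mathrm{id},\qquad\int_0^1|p_t|\,dt\le\sqrt\tau,$$
and $d(y_t,x)^2\le C_1n\tau$ whenever $p_t\neq0$.

\begin{lemma}\label{Lem:pair}
Let $r\le r_1$ and $\tau\le\min(s_0,C\bar r^2/n)$. Every $\tau$-pair at $x$ satisfies
$$B(x,r)\subset B(x^+,r')\cup B(x^-,r'),\qquad r'=r+C\bar r/n.$$
\end{lemma}

\begin{proof}
Let $o\in B(x,r)$. In case (I) the group law gives $x^\pm=x\cdot(\pm h,\pm\beta+\gamma)$ with $|h|^2\le\tau$, $|\beta|^2\le C_1n\tau^2$ and $|\gamma|\le\tau$. If $o^{-1}x=(z,t)$, the mean of the two numbers $d(x^\pm,o)^4$ is
$$(|z|^2+|h|^2)^2+4\langle z,h\rangle^2+16|t+\gamma|^2+16\big|\beta+\tfrac12[z,h]\big|^2\le r^4(1+C/n).$$

In the other cases $\kappa_t=\kappa(y_t,p_t)$ is a Killing field, and $\nabla\kappa_t$ has operator norm at most $C|p_t|$ at $y_t$. Indeed, it vanishes there in case (III). In case (II) one uses Koszul's formula and the bound $|[U,V]|\le C|U||V|$ in the Lie algebra. The second derivative of a Killing field is given by the curvature tensor, so $|\kappa_t|+\|\nabla\kappa_t\|\le C|p_t|$ on $B(y_t,2)$.

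The curves $t\mapsto(g_t^\pm)^{-1}g_1^\pm x$ join $x^\pm$ to $x$ with velocity $\mp\kappa_t$. Thus they have length at most $C\sqrt\tau\le\bar r/4$, and we may assume $d(x,o)>r/2$. Take $o'$ at distance $\bar r/2$ from $x$ on a minimizing geodesic to $o$, and put $\phi=d(\cdot,o')$. By Hessian comparison, $\kappa_t\phi$ has Lipschitz constant at most $C|p_t|/\bar r$ on $B(x,\bar r/4)$. Therefore
$$\phi(x^\pm)\le\phi(x)\pm\int_0^1\kappa_t\phi(x)\,dt+C\tau/\bar r .$$
For one of the signs we get $d(x^\pm,o)\le\phi(x^\pm)+d(o',o)\le d(x,o)+C\bar r/n$.
\end{proof}

\subsection{Carnot--Carath\'eodory balls}

\begin{proof}[Proof of Corollary \ref{CC}]
Here $\nu=1$. Since $\varpi\le1$, the unit Carnot--Carath\'eodory ball lies in the unit Kor\'anyi ball. The latter has volume
$$v\int(1-16t^2)_+^{(n-1)/4}\,dt\le Cv/\sqrt n,$$
where $v$ is the volume of the unit ball of $\R^{n-1}$. Lifting two sides of an isosceles triangle of area $|t|$, one joins the origin to $(z,t)$ by a horizontal path of length $(|z|^2+16t^2/|z|^2)^{1/2}$. So the former ball contains $\{1/2\le|z|<1-64/n,\ |t|\le n^{-1/2}\}$, and the two volumes are comparable. By dilation, the Carnot--Carath\'eodory maximal function is at most $CMf$.
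\end{proof}

\section{From the extension problem to the heat equation}\label{Section:Extension}

Put $c=a^2$ and $\varphi(y)=1/\cosh(y/12)$. For $\rho\in J$ consider the kernels
$$
K_\rho=\frac{e^{-\ell}\varphi(\ell-\rho)}{c(\rho)},\qquad
\widehat K_\rho=\vartheta K_\rho,\qquad\vartheta=\frac{c(\rho)}{c(\ell)}\,\varpi,
$$
extended by zero to $d\ge r_*$. By \eqref{green} and Lemma \ref{Lem:a}, the mass of each kernel on the shell $[\ell,\ell+d\ell]$ is at most $Ce^{-|\ell-\rho|/20}d\ell$. Moreover $|\partial_\rho K_\rho|\le K_\rho/10$ and $|\partial^2_\rho K_\rho|\le CK_\rho$.

Again by \eqref{green}, $\Delta(e^{-\ell}F(\ell))=e^{-\ell}(F''-F')|\nabla\ell|^2$. For $F=\varphi(\cdot-\rho)$ this holds on $X$ in the sense of distributions, because the flux through a level set of $\ell$ is $O(|F-F'|)$, which vanishes as $\ell\to\pm\infty$. Fix $0\le f\in C_c^\infty(X)$ and let $u(\cdot,\rho)$ and $\widehat u(\cdot,\rho)$ be the integrals of $f$ against the two kernels. We obtain the extension equation
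\begin{equation}\label{wave}
\widehat u_{\rho\rho}+\widehat u_\rho=c(\rho)\Delta u,\qquad|u_\rho|\le u/10,\qquad\int_X(u+\widehat u)\le C\|f\|_1 .
\end{equation}
The associated heat time is $\tau(\rho)=2\int_{\min J}^\rho c$.

\begin{proposition}\label{Prop:majorant}
There is $\theta\in(0,1)$ with the following property. Let $\rho_j=\min J+\theta+j$, $j\ge0$, run through $J$, and put $\tau_j=\tau(\rho_j)$. Then there are functions $U_j\ge0$ such that
$$U_{j+1}\ge P_{\tau_{j+1}-\tau_j}U_j,\qquad\int_XU_j\le C\|f\|_1,\qquad U_j\ge1\ \text{ a.e. on }\{u(\cdot,\rho_j)\ge1\}.$$
\end{proposition}

\begin{proof}
Double integrals are over $X\times J$. Write $\widehat u-u=e+e^*$, where $e$ is the contribution of $\ell\in J$. Put $R=e_\rho+e$ and $R^*=e^*_{\rho\rho}+e^*_\rho$. Then
\begin{equation}\label{damped}
u_{\rho\rho}+u_\rho+R_\rho+R^*=c\Delta u .
\end{equation}
The decay of the kernels gives $\iint|R^*|\le C\|f\|_1$ and $\int_X|R|\le C\|f\|_1$.

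The kernels of $R$ and $R_\rho$ are bounded by $C(|\vartheta-1|+\delta(\rho))K_\rho\one_{\{\ell\in J\}}$. For $\ell,\rho\in J$,
$$(\vartheta-1)^2\le2(1-\varpi)^2+Ce^{|\ell-\rho|/50}\,|\ell-\rho|\,\Big|\int_\ell^\rho\delta^2\Big|.$$
So the Cauchy--Schwarz inequality and Lemma \ref{Lem:a}(i) give $R^2+R_\rho^2\le uN$ for a function $N$ with $\iint N\le C\|f\|_1$. Let
$$\phi=\frac u{1+u},\qquad\psi=(1+u)^{-2},\qquad\psi'=-2(1+u)^{-3}.$$
Then $\iint\psi(R^2+R_\rho^2)\le C\|f\|_1$ and $|\psi'u_\rho|\le\psi/5$.

We claim that $S=\iint c\psi|\nabla u|^2$ and $T=\iint\psi u_\rho^2$ are at most $C\|f\|_1$. They are finite, and we may integrate by parts, because $u$, $\Delta u$ and their derivatives in $\rho$ lie in $L^1\cap L^\infty$. Multiplying \eqref{damped} by $\phi$ we get
$$S\le T+\iint\psi u_\rho R+C\|f\|_1\le2T+C\|f\|_1 .$$
Multiplying it by $\psi u_\rho$ we get
\begin{align*}
T={}&\frac12\iint\psi'u_\rho\big(u_\rho^2-c|\nabla u|^2\big)+\frac12\iint c'\psi|\nabla u|^2\\
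&-\iint\psi u_\rho(R_\rho+R^*)-\frac12\Big[\int_X\psi\big(u_\rho^2+c|\nabla u|^2\big)\Big]_{\min J}^{\max J}.
\end{align*}
The boundary terms are $O(\|f\|_1)$, since $\int_Xc\psi|\nabla u|^2=-\int_X\phi\,(\widehat u_{\rho\rho}+\widehat u_\rho)$. Thus
$$T\le\tfrac1{10}T+\big(\tfrac1{10}+\tfrac1{200}\big)S+C(T\|f\|_1)^{1/2}+C\|f\|_1,$$
and the claim follows.

Put $H=\psi(u_\rho+R)$. Equation \eqref{damped} can be written as
$$(\partial_\rho-c\Delta)(\phi+H)=\Sigma-c\Delta H,\qquad\Sigma=\psi'\big(u_\rho^2+u_\rho R-c|\nabla u|^2\big)-\psi R^*,$$
and we have shown that $\iint(|\Sigma|+H^2)\le C\|f\|_1$. Duhamel's formula gives $\phi\le\Pi+|H|+|\widetilde H|$, where
\begin{align*}
\Pi(\rho)&=P_{\tau(\rho)}|\phi+H|(\min J)+\int_{\min J}^\rho P_{\tau(\rho)-\tau(\rho')}|\Sigma(\rho')|\,d\rho',\\
\widetilde H(\rho)&=\int_{\min J}^\rho c(\rho')\Delta P_{\tau(\rho)-\tau(\rho')}H(\rho')\,d\rho'.
\end{align*}
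At a point $\lambda$ of the spectrum of $-\Delta/2$, the map $H\mapsto-\widetilde H$ has kernel
$$2\lambda c(\rho')e^{-\lambda(\tau(\rho)-\tau(\rho'))}\one_{\{\rho'<\rho\}}.$$
Its integrals in $\rho'$ and in $\rho$ are bounded, as $c(\rho')\le Cc(\rho)$. Schur's test yields $\iint\widetilde H^2\le C\|f\|_1$.

By Chebyshev's inequality we can now choose $\theta$ so that the sets $\Omega_j=\{(|H|+|\widetilde H|)(\cdot,\rho_j)>1/4\}$ satisfy $\sum_j|\Omega_j|\le C\|f\|_1$. Since $\phi\ge1/2$ where $u\ge1$, the functions
$$U_j=4\Pi(\rho_j)+\sum_{i\le j}P_{\tau_j-\tau_i}\one_{\Omega_i}$$
have the stated properties.
\end{proof}

\section{Random displacements of Brownian paths}\label{Section:Paths}

This section and the next one prove the following result, in which $f$ plays no role.

\begin{proposition}\label{Prop:spread}
Let $\Tc\subset[0,s_0)$ be finite, and let $(E_\tau)_{\tau\in\Tc}$ be disjoint bounded Borel sets with union $E$. Let $F_\tau$ be Borel sets such that every $\tau$-pair at a point of $E_\tau$ has a member in $F_\tau$. Then there are functions $\sigma_\tau\ge0$, vanishing off $F_\tau$, such that
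$$\frac{|E|}4\le\sum_\tau\int_X\sigma_\tau\le|E|,\qquad
\sum_{\tau,\tau'}\langle\sigma_\tau,P_{|\tau-\tau'|}\sigma_{\tau'}\rangle\le C|E| .$$
\end{proposition}

We discard the null sets $E_\tau$. We also change the unit of time so that $s_0=1$, rescaling $\Delta$ and the lengths of vectors accordingly. Parts (ii) and (iii) of Lemma \ref{Lem:heat} and the condition $\int|p_t|\,dt\le\sqrt\tau$ keep their form.

\subsection{The conditioned process}
Choose $\varepsilon>0$ so small that $h_\tau=P_\varepsilon\one_{E_\tau}$ satisfies $\sum_\tau\int_{E_\tau}h_\tau\ge\frac78|E|$. Let $\WW$ be the law of Brownian motion $(Y_t)_{0\le t\le1}$ with the volume as initial measure. Give the pair $(Y,\tau)$ the probability law
$$\QQ=|E|^{-1}h_\tau(Y_1)\,\WW(dY).$$

The label $\tau$ will be revealed gradually. Let $\Dc_m$ be the family of dyadic subintervals of $[0,1)$ of length $2^{-m}$, and let $I^-,I^+$ be the left and right halves of $I$. Put $t_m=1-2^{-m}$ and $L_m=[t_m,t_{m+1})$. For $t\in L_m$, let $I_t\in\Dc_m$ be the interval containing $\tau$. We work in the filtration generated by $(Y_t,I_t)$. Put
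$$b_I(t,\cdot)=\sum_{\tau\in I}P_{1-t}h_\tau,\qquad b_t=b_{I_t}(t,Y_t)\in(0,1],\qquad v_t=\nabla\log b_{I_t}(t,Y_t).$$
Then $b_t/|E|$ is the density of $(Y|_{[0,t]},I_t)$ with respect to $\WW$ times counting measure. Under $\QQ$, the process $Y$ is a Brownian motion with drift $v$. Let $dW$ denote its martingale part. We have
\begin{equation}\label{ito}
d\log b_t=\langle v_t,dW_t\rangle+\tfrac12|v_t|^2dt,
\end{equation}
apart from finitely many \emph{downward} jumps at the times $t_m$.

Let $T_0$ be the first time at which $0\notin I_t$, with $T_0=1$ if $\tau=0$. Then $1-T_0\le\tau$, and
\begin{equation}\label{initial}
\EE\int_0^{T_0}b_t^{1/4}|v_t|^2dt\le C.
\end{equation}
Indeed, for $I=[0,2^{-m})$ and $t\in L_m$, the quantity $\int_Xb_I^{5/4}\le|E|$ has derivative $\frac5{32}|E|\,\EE[b_t^{1/4}|v_t|^2;t<T_0]$. When $I$ is replaced by $I^-$ it drops by at most $\frac54\int_Xb_{I^+}$, and these drops add up to at most $\frac54|E|$.

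\subsection{The displacements}
We divide the time after $T_0$ into stages. In each stage we shall raise or lower the density of the path at random, hold it for a while, and restore it. The path will reveal which choice was made, so the mixture of the two choices has smaller density.

Let $k_0$ be a large absolute integer and $k_i=k_0+\lfloor i^{1/3}\rfloor$. In stage $i\ge1$ put
$$z_t=k_i^2-\log b_t\ge k_i^2,\qquad\omega(z)=\sum_{k\ge k_i}e^{-k-z/k}.$$
Since $k+z/k=2\sqrt z+(k-\sqrt z)^2/k$, we have for $z\ge k_i^2$ and $k\ge k_i$
\begin{equation}\label{omega}
\omega(z)\ge e^{-1-2\sqrt z},\qquad e^{-k-z/k}\le e^{1-\sqrt k/9}\omega(z)\quad\text{if }|z-k^2|>k^{7/4}.
\end{equation}
The stage ends at the first time $T_i$ at which the clock $\int_{T_{i-1}}^t\omega(z_s)|v_s|^2ds$ reaches $1$. If there is no such time, $T_i=1$. By \eqref{omega},
\begin{equation}\label{stage}
\int_{T_{i-1}}^{T_i}b_t^{1/4}|v_t|^2dt\le e^{2k_i+5}.
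\end{equation}
As $v$ is bounded along each path, there is $i_*$ with $\QQ(T_{i_*}<1)\le1/16$. Only the stages $i\le i_*$ are used.

Enlarge the probability space by independent uniform variables $\xi_i,\xi_i'\in(0,1)$ and independent symmetric signs $\eta_i$, all known at time $0$. Let $S$ be the first time at which the clock of stage $i$ reaches $\xi_i$, or $S=1$ if there is none. If $S<1$, use $\xi_i'$ to choose an integer $k\ge k_i$ with probability $e^{-k-z_S/k}/\omega(z_S)$. Put $dA^k_t=e^{-z_t/k}|v_t|^2dt$. For $\Psi\ge0$,
\begin{equation}\label{sampling}
\EE\big[\Psi(S,k);S<1\,\big|\,Y,\tau\big]=\sum_{k\ge k_i}e^{-k}\int_{T_{i-1}}^{T_i}\Psi(t,k)\,dA^k_t .
\end{equation}
For the chosen $k$ set
$$A_t=A^k_t-A^k_S,\qquad\alpha=2k^{7/4},\qquad q=e^{k/4},\qquad\Lambda=e^{2\alpha/k}.$$
Let $\chi$ be the continuous function which is linear on $[0,q]$ and on $[q^2,q^2+q]$, equals $\alpha$ on $[q,q^2]$, and vanishes off $(0,q^2+q)$. The \emph{trial} of stage $i$ starts at $S$ and is complete when $A_t$ reaches $q^2+q$. Define
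$$p_t=\eta_i\chi'(A_t)e^{-z_t/k}v_t\quad\text{for }S\le t<T_i,$$
and $p_t=0$ outside these intervals. For large $k_0$,
\begin{equation}\label{push}
\int_S^t\langle p,v\rangle=\eta_i\chi(A_t),\qquad\int_S^{T_i}|p|^2\le\frac{2\alpha^2}q,\qquad|p|\le\frac{|v|}{10}.
\end{equation}
In particular $\int_0^1|p|^2$ is bounded by a constant which is less than $1$ and tends to $0$ as $k_0\to\infty$. Finally, let
$$g_t^{-1}\dot g_t=\kappa(Y_t,p_t),\qquad g_0=\mathrm{id},\qquad Y'_t=g_tY_t .$$
Since the $g_t$ are isometries, $Y'$ is a Brownian motion with drift $w_t=(g_t)_*(v_t+p_t)$.

\begin{lemma}\label{Lem:density}
For fixed $\xi,\xi',\eta$, the path $Y|_{[0,t]}$ is determined by $(Y'|_{[0,t]},I_t)$. The latter has a density $b^\eta_t/|E|$, which is positive on all paths and all intervals meeting $\Tc$, and
$$\log b_t^\eta=\log b_t+\int_0^t\langle p,v\rangle+N_t,\qquad N_t=\int_0^t\langle p,dW\rangle+\frac12\int_0^t|p|^2 .$$
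\end{lemma}

\begin{proof}
Given any continuous path $Y'$, substitute $Y=g^{-1}Y'$ in the construction. We get ordinary differential equations for $g$ and the clocks. Their coefficients are locally Lipschitz between finitely many switching times. There is no explosion, because $\dot gg^{-1}=\kappa(Y',g_*p)$ and $\int|p|\le1$. Thus $Y\mapsto Y'$ is a bijection of path space with nonanticipating inverse. By Girsanov's theorem it carries $\WW$ to
$$\exp\Big(\int\langle g_*p,dY'\rangle-\frac12\int|p|^2\Big)\,\WW,$$
with an It\^o integral. It remains to multiply by $b_t$ and to use $dY'=g_*(dW+(v+p)\,dt)$.
\end{proof}

\subsection{The gain in density}
We say that stage $i$ has a \emph{fault} at a time $t\in[S,T_i]$, not later than the completion of its trial, if one of the following occurs.
\begin{itemize}
\item[(F1)] $t=T_i$.
\item[(F2)] $|N_t-N_S|\ge1$.
\item[(F3)] For $L=q^2$ or $L=10q^2/\Lambda$, the set $\{s\in[S,t]:A_s\le L,\ |z_s-k^2|>k^{7/4}\}$ has $dA$-measure at least $L/100$.
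\item[(F4)] $z_t\le2\alpha$.
\end{itemize}
If $S=1$ there is no trial and no fault.

\begin{lemma}\label{Lem:fault}
For every choice of the signs, stage $i$ has a fault with probability at most $e^{-\sqrt{k_i}/10}$.
\end{lemma}

\begin{proof}
Sums are over $k\ge k_i$. Fault (F1) requires $A^k_{T_i}-A^k_S\le2q^2$. By \eqref{sampling} its probability is at most $\sum2e^{-k/2}$. By \eqref{push} and Doob's inequality, (F2) has probability at most $Ce^{-k_i/5}$.

Consider the measure in (F3) at $t=T_i$, divided by $L$. By \eqref{sampling}, Fubini's theorem and \eqref{omega}, its expectation is at most
$$\EE\sum e^{-k}\int_{T_{i-1}}^{T_i}\one_{\{|z_t-k^2|>k^{7/4}\}}\,dA_t^k\le\sum e^{1-\sqrt k/9}.$$
This bounds the probability of (F3), up to a factor $200$. It also bounds the probability that $z_S\le2\alpha+1$.

If $z_S>2\alpha+1$, apply \eqref{ito} to a smooth nonincreasing function of $z_t$ which equals $1$ up to $2\alpha$ and $0$ from $2\alpha+1$ on. Jumps can only decrease it. So the remaining probability of (F4) is at most
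$$C\,\EE\int_S^{T_i}\one_{\{A_t\le2q^2,\ z_t\le2\alpha+1\}}|v_t|^2dt\le C\sum e^{-k}\,q^2\,e^{2\sqrt{2\alpha+1}},$$
again by \eqref{sampling} and \eqref{omega}. The sum of all these bounds is at most $e^{-\sqrt{k_i}/10}$ when $k_0$ is large.
\end{proof}

Regard the $b_t^\eta$ as functions of $(Y'|_{[0,t]},I_t)$. Let $b_t^{(i)}$ be their average over the signs $\eta_j$, $j>i$, and put $\bar b_t=b^{(0)}_t$. Let $e^{D^i_t}$ be the quotient of $b_t^{(i)}$ by the same function with $\eta_i$ reversed. Then $D_t^i=0$ for $t\le T_{i-1}$, and
\begin{equation}\label{product}
\bar b_t=b_t^\eta\prod_{i\le i_*}\frac{1+e^{-D_t^i}}2 .
\end{equation}

\begin{lemma}\label{Lem:gain}
Let $R=k_i^{1/4}$. Outside an event of probability $Ce^{-R/4}$, we have $D^i_t\ge-R$ for all $t$, and $D^i_t\ge\log2$ for $T_i\le t<1$.
\end{lemma}

\begin{proof}
Fix the earlier signs. Let $\QQ^\pm$ be the law of $(\xi,\xi',Y',\tau)$ given $\eta_i=\pm1$, and let $e^{D_t}$ be the density process of $\QQ^+$ with respect to $\QQ^-$. Thus $D^i=\eta_iD$. From one path $Y'$, Lemma \ref{Lem:density} reconstructs two versions $z^\pm,v^\pm,w^\pm,A^\pm,T_i^\pm$ of stage $i$, with the same $S$ and $k$. Let $\zeta^\pm\le\infty$ be their first fault times. Up to time $\min T_i^\pm$, the quadratic variation of the continuous part of $D$ is $\langle D\rangle=\int|w^+-w^-|^2$. Let $\varrho$ be the first time at which $|D|\ge R$ or $\langle D\rangle\ge8R$.

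Suppose that $S<1$. Let $H$ be the first time at which $A^+$ or $A^-$ reaches $q^2$, or one of the two versions of the stage ends. We claim that
\begin{equation}\label{claim}
\min(\varrho,\zeta^+,\zeta^-)\le H .
\end{equation}
Assume the contrary. By (F1), $H<\min T_i^\pm$. By (F2), \eqref{push} and Lemma \ref{Lem:density},
$$|z^+-z^--\chi(A^+)-\chi(A^-)|\le R+2\le k\quad\text{on }[S,H].$$
Also $|v^\pm|^2\le3|v^\mp|^2+3|w^+-w^-|^2$, by \eqref{push}. Let $\Gamma$ be the part of $[S,H]$ on which $A^+\ge q$ and $A^-\ge q$. There $|z^+-z^--2\alpha|\le k$. Writing $A^\pm(B)$ for the $dA^\pm$-measure of $B\subset[S,H]$, we obtain
$$A^\pm(B)\le9\Lambda A^\mp(B)+24R,\qquad A^+(B)\le9\Lambda^{-1}A^-(B)+24R\quad\text{if }B\subset\Gamma .$$
By the first inequality, both measures of $[S,H]\setminus\Gamma$ are at most $10\Lambda q$, which is $o(q^2/\Lambda)$ as $k\to\infty$. By the second, $A^+_H\le10q^2/\Lambda<q^2$. Hence $A_H^-=q^2$.

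Now take $B=\{t\in\Gamma:|z_t^--k^2|\le k^{7/4}\}$. The minus version has no fault (F3), so $A^-(B)\ge0.95\,q^2$. On $B$ we have $z^+\ge k^2+3k^{7/4}-k$. The plus version has no fault (F3) either, so $A^+(B)\le q^2/(10\Lambda)$. It follows that $0.95\,q^2\le0.9\,q^2+24R$, which is false. This proves \eqref{claim}.

We finish under $\QQ^+$, the argument under $\QQ^-$ being symmetric. By Lemma \ref{Lem:fault},
$$\QQ^+(\zeta^+<\infty)\le e^{-\sqrt{k_i}/10},\qquad\QQ^+(\zeta^-<\varrho)\le e^R\,\QQ^-(\zeta^-<\infty)\le e^{R-\sqrt{k_i}/10}.$$
Outside these events, $T_i^+<1$ implies $\varrho\le T_i^+$, by \eqref{claim}. Next, $e^{-D}$ is a positive martingale, continuous except at the times $t_m$. So $\exp(-D/2+\langle D\rangle/8)$ is a supermartingale. Outside an event of probability $e^{-R/4}$ we thus have $D>\langle D\rangle/4-R/2$ at all times. In that case $D\geq -R$, and $D_\varrho\ge R$ if $\varrho$ is finite. Finally, the probability that $e^{-D}$ rises from a value at most $e^{-R}$ to $1/2$ is at most $2e^{-R}$.
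\end{proof}

Put $\Bs_t=(4/5)^ib_t^{1/2}$ for $T_{i-1}\le t<T_i$, and $\Bs_t=b_t^{1/2}$ for $t<T_0$. We now fix $k_0$ so large that the following hold together with probability at least $15/16$: no stage has a fault, $\sup|N|\le1$, and the conclusions of Lemma \ref{Lem:gain} hold for all $i$. On this event all trials are completed, and $\int_0^t\langle p,v\rangle\le z_t/2$ in every stage, by (F4). So \eqref{product} gives, in stage $i$,
$$\bar b_t\le e^{1+k_i^2/2+k_i}(3/4)^{i-1}b_t^{1/2}\le C_0\Bs_t,$$
with $C_0\geq1$, because $k_i^2=O(i^{2/3})$. Let
$$\zeta=\min\big(T_{i_*},\inf\{t:\bar b_t>C_0\Bs_t\}\big).$$
Then $\QQ(\zeta<1)\le1/8$. Let $Z$ be equal to $Y'$ up to time $\zeta$ and continue afterwards as a Brownian motion without drift.

Recall that $\bar b_t/|E|$ is the density of $(Y'|_{[0,t]},I_t)$ given $\xi,\xi'$. Therefore, for $\phi\ge0$,
\begin{equation}\label{A}
|E|\,\EE\big[\phi(Z_t)\Bs_t^{-1};\,I_t=I,\ t<\zeta\big]\le C_0\int_X\phi .
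\end{equation}
By \eqref{initial}, \eqref{stage} and Lemma \ref{Lem:heat}(ii), we also have
\begin{equation}\label{B}
\EE\int_0^\zeta\Bs_t^{1/2}|w_t|^2dt\le C,\qquad(1-t)|w_t|^2\le C\Bs_t^{-1/2}\quad(t<\zeta).
\end{equation}

\section{Energy of the displaced measure}\label{Section:Energy}

For $I\in\Dc_m$ and $t\ge t_m$, let $\beta_I(t)$ be the measure $|E|\,\QQ(Z_t\in\cdot\,,\tau\in I)$. Let $V_I(t)$, $j_I(t)$ and $e_I(t)$ be the measures obtained by inserting $\one_{\{t<\zeta\}}$ and the weights $w_t$, $|w_t|$ and $\Bs_t^{1/2}|w_t|^2$, respectively. We identify measures with their densities.

For $t\in L_m$, \eqref{A} and the Cauchy--Schwarz inequality show that $j_I^2$ is at most $C_0$ times the density with weight $\Bs_t|w_t|^2$. For $t\in L_{m+l}$ we apply this to the $2^l$ subintervals of $I$ in $\Dc_{m+l}$. If $j_I'$ is the part of $j_I$ coming from $\Bs_t\le2^{-l}$, we get
\begin{equation}\label{flux}
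j_I^2\le C_02^le_I,\qquad(j_I')^2\le C_02^{l/2}e_I,\qquad\sum_I\int_{L_{m+l}}\int_Xe_I\le C|E| .
\end{equation}
The last bound is \eqref{B}. Here and below $\sum_I$ runs over all $m$ and all $I\in\Dc_m$, and norms are those of $L^2(X)$. It\^o's formula gives
\begin{equation}\label{duhamel}
\beta_I(t')=P_{t'-t}\beta_I(t)-\int_t^{t'}P_{t'-s}\dv V_I(s)\,ds,\qquad t_m\le t\le t'\le1 .
\end{equation}
Put $\sigma_I=\beta_I(1)=\sum_{\tau\in I}\sigma_\tau$, where $\sigma_\tau$ is the part with label $\tau$. Define the nonnegative quadratic forms
$$\Qc_I(F)=\langle F,(P_{|I|}-P_{2|I|})F\rangle .$$

\begin{lemma}\label{Lem:dyadic}
We have $\mathcal E_0:=\|P_1\sigma_{[0,1)}\|^2+\sum_I\Qc_I(\sigma_I)\le C|E|$.
\end{lemma}

\begin{proof}
The energy inequality for \eqref{duhamel} reads
$$\|\beta_I(t_{m+1})\|^2+\frac12\int_{L_m}\|\nabla\beta_I\|^2\le\|\beta_I(t_m)\|^2+2\int_{L_m}\|j_I\|^2 .$$
By positivity $\|\beta_{I^-}\|^2+\|\beta_{I^+}\|^2\le\|\beta_I\|^2$, and $\|\beta_{[0,1)}(0)\|^2\le|E|$. Summing, we see that the densities lie in $L^2$ and that
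\begin{equation}\label{gradient}
\sum_I\int_{L_m}\|\nabla\beta_I\|^2\le C|E| .
\end{equation}
Write $P=P_{|I|/2}$ and $F_{I,l}=\int_{L_{m+l}}\|P\dv V_I\|$. By the spectral theorem, $\Qc_I(F)$ is bounded both by $|I|\,\|\nabla F\|^2$ and by $\|PF\|^2$. So \eqref{duhamel} gives, for $t\in L_m$,
$$\Qc_I(\sigma_I)^{1/2}\le|I|^{1/2}\|\nabla\beta_I(t)\|+\sum_{l\ge0}F_{I,l}.$$
Similarly $\|P_1\sigma_{[0,1)}\|\le|E|^{1/2}+\sum_lF_{[0,1),l}$. In view of \eqref{gradient} and Minkowski's inequality, it is enough to prove
\begin{equation}\label{decay}
\sum_IF_{I,l}^2\le C(l+1)^22^{-l/4}|E| .
\end{equation}
By Lemma \ref{Lem:heat}(iii), for any $\Lambda\geq1$,
\begin{equation}\label{F}
F_{I,l}^2\le C2^{-l}\int_{L_{m+l}}\big(\Lambda^2\|Pj_I\|^2+\Lambda^{-2}\|j_I\|^2\big).
\end{equation}
With $\Lambda=1$, this and \eqref{flux} give the first estimate $\sum_IF_{I,l}^2\le C|E|$.

To improve it, fix $t\in L_{m+l}$. Put $j_I''=j_I-j_I'$, and let $\pi$ be the result of applying $P$ to the measure $|E|\,\QQ(Z_t\in\cdot\,,\tau\in I,t_m<\zeta)$. This measure also satisfies \eqref{duhamel}, and by \eqref{A} its density at time $t_m$ is at most $C_0$. Hence $\pi\le C_0+\pi'$, where $\pi'\geq0$ and $\|\pi'\|\le\sum_{l'\le l}F_{I,l'}$. The Cauchy--Schwarz inequality and the second bound in \eqref{B} give, respectively,
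$$(Pj_I'')^2\le2^{l/2}\pi\,Pe_I,\qquad(Pj_I'')^2\le C2^{3l/2}|I|^{-1}\pi^2 .$$
We use the former where $\pi\le2C_0$. Elsewhere $\pi\le2\pi'$, and we use the latter. Together with \eqref{flux} and the first estimate, this yields
$$\sum_I\int_{L_{m+l}}\|Pj_I\|^2\le C2^{l/2}\Big(|E|+\sum_I\Big(\sum_{l'\le l}F_{I,l'}\Big)^2\Big)\le C(l+1)^22^{l/2}|E| .$$
Now \eqref{F} with $\Lambda=2^{l/8}$ gives \eqref{decay}.
\end{proof}

The next lemma uses only that the $\sigma_\tau$ are nonnegative.

\begin{lemma}\label{Lem:real}
We have $\sum_{\tau,\tau'}\langle\sigma_\tau,P_{|\tau-\tau'|}\sigma_{\tau'}\rangle\le C\mathcal E_0$.
\end{lemma}

\begin{proof}
By telescoping,
$$\mathcal E_0=\sum_\tau\|\sigma_\tau\|^2+2\sum_I\langle\sigma_{I^-},P_{|I|}\sigma_{I^+}\rangle .$$
Let $\theta_I(\tau)=\one_I(\tau)(\tau-\min I)/|I|$ and $M_I=\sum_\tau\theta_I(\tau)\sigma_\tau$. The sum $\mathcal E_1=\sum_I\Qc_I(M_I)$ is finite, because short intervals contain at most one label. We have $0\le M_I\le\sigma_I$, $\Qc_I\le2\Qc_{I^\pm}$ and $2M_I=M_{I^-}+(M_{I^+}+\sigma_{I^+})$. Estimating the cross term by positivity,
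$$4\Qc_I(M_I)\le2\Qc_{I^-}(M_{I^-})+3\Qc_{I^+}(M_{I^+})+6\Qc_{I^+}(\sigma_{I^+})+4\langle\sigma_{I^-},P_{|I|}\sigma_{I^+}\rangle .$$
Summation gives $\mathcal E_1\le8\mathcal E_0$.

By the spectral theorem, the lemma now follows from a scalar inequality. For $\lambda\ge0$ and a finitely supported complex measure $\varsigma$ on $[0,1)$,
\begin{equation}\label{scalar}
\iint e^{-\lambda|\tau-\tau'|}d\varsigma\,d\bar\varsigma\le C\one_{\{\lambda\le1\}}|\varsigma([0,1))|^2+C\sum_{\lambda|I|\le1}\lambda|I|\big(|\varsigma(I)|^2+|\varsigma(\theta_I)|^2\big).
\end{equation}
For $\lambda>0$ the left side is the supremum of $|\int\phi\,d\varsigma|^2$ over all $\phi$ with $\int_\R(|\phi'|^2+\lambda^2|\phi|^2)\le2\lambda$. Let $m\ge0$ be minimal with $\lambda2^{-m}\le1$. The Faber--Schauder expansion of $\phi$ on $[0,1)$ is
$$\phi=\sum_{I\in\Dc_m}\big(\phi(\min I)\one_I+d_I\theta_I\big)+\sum_{|I|\le2^{-m}}c_I\big(\theta_{I^-}+\one_{I^+}-\theta_{I^+}\big).$$
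Here $\sum|d_I|^2/|I|+4\sum|c_I|^2/|I|=\int_0^1|\phi'|^2\le2\lambda$. Sobolev's inequality gives $\sum_{I\in\Dc_m}|\phi(\min I)|^2\le C$. Since $\lambda2^{-m}>1/2$ when $m>0$, the Cauchy--Schwarz inequality yields \eqref{scalar}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:spread}]
We have $p=0$ before $T_0$, and $1-T_0\le\tau$. Thus $\int|p|\le\sqrt\tau$. Given $\tau$, the reversed path $Y_{1-s}$ is a Brownian motion, so Lemma \ref{Lem:heat}(i) applies to it. Reversing all the signs changes $p$ into $-p$. Hence, with probability at least $3/4$, we have $Y_1\in E_\tau$ and the endpoints $Y'_1$ for $\eta$ and $-\eta$ form a $\tau$-pair at $Y_1$. Consequently
$$\QQ(Z_1\in F_\tau)\ge\tfrac38-\QQ(\zeta<1)\ge\tfrac14 .$$
Replace $\sigma_\tau$ by $\sigma_\tau\one_{F_\tau}$. This does not increase the energy, which is at most $C|E|$ by Lemmas \ref{Lem:dyadic} and \ref{Lem:real}.
\end{proof}

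\section{Proof of Theorem \ref{main}}\label{Section:Proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $0\le f\in C_c^\infty(X)$, and let $E$ be the set of points at which some average of $f$ with admissible radius exceeds a large absolute constant $\lambda_0$. By Lemma \ref{Lem:reduction}, homogeneity and density, it suffices to show that $|E|\le C\|f\|_1$.

Take $\rho_j$, $\tau_j$ and $U_j$ from Proposition \ref{Prop:majorant}, and put $F_j=\{u(\cdot,\rho_j)\ge1\}$. By Lemma \ref{Lem:a}(iii), admissible radii satisfy $\ell(r)\ge\min J+1$. So we can split $E$ into disjoint bounded Borel sets $E_j$, in such a way that each $x\in E_j$ has an average larger than $\lambda_0$ for an admissible $r$ with $\rho_j\le\ell(r)<\rho_j+1$.

Fix such $x$ and $r$, and let $\tau\le\min(\tau_j,s_0)$. If $r\le1$ then $\tau_j\le2\int_{r_0}^ra\,dr\le Cr^2/n$. So Lemma \ref{Lem:pair} applies for every admissible $r$. For each $\tau$-pair at $x$, one of the balls $B(x^\pm,r')$ carries at least half of the mass of $f$ on $B(x,r)$. By Lemma \ref{Lem:a} and \eqref{green},
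$$\ell(r')\le\rho_j+C,\qquad|B(x,r)|\ge c(\rho_j)e^{\rho_j}/C .$$
The kernel $K_{\rho_j}$ decreases with the distance, so it is at least $1/(C|B(x,r)|)$ at distances up to $r'$. If $\lambda_0$ is large enough, one of the points $x^\pm$ therefore lies in $F_j$.

Group the indices $j$ according to the integer $m$ for which $\tau_j\in[ms_0,(m+1)s_0)$. Let $E^m$ be the union of the sets $E_j$ in group $m$. We apply Proposition \ref{Prop:spread} to each group, with labels $\tau_j-ms_0$, and obtain functions $\sigma_j$. Let $(B_s)_{s\ge0}$ be Brownian motion with the volume as initial measure. On its path space put
$$N_m=\sum_{j\text{ in group }m}\sigma_j(B_{\tau_j}),\qquad N=\sum_mN_m .$$
Then $|E^m|/4\le\int N_m\le|E^m|$ and $\int N_m^2\le C|E^m|$.

We claim that $\int N^2\le C|E|$. In case (I) there are at most $C$ groups, since $\tau_j\le C/n$. In the other cases the spectrum of $-\Delta$ lies in $[n,\infty)$, apart from the constants when $X$ is compact. This follows from $\mu\ge n-1$ in case (II), and from Lichnerowicz's theorem in case (III). By the Markov property, for $m'>m$,
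$$\int N_mN_{m'}\le\frac{|E^m||E^{m'}|}{|X|}+Ce^{-(m'-m-1)/(2C_1)}|E^m|^{1/2}|E^{m'}|^{1/2},$$
and the claim follows by summation.

Finally, Brownian motion is reversible, so $U_j(B_{\tau_j})$ is a nonnegative supermartingale when $j$ decreases. On almost every path with $N>0$ it reaches the value $1$ or more. By the maximal inequality for supermartingales, the set $\{N>0\}$ has measure at most $\sup_j\int U_j\le C\|f\|_1$. The Cauchy--Schwarz inequality now gives
$$\tfrac14|E|\le\int N\le C|E|^{1/2}\|f\|_1^{1/2},$$
and so $|E|\le C\|f\|_1$.
\end{proof}

\section{Appendix: The Green coordinate on compact spaces}

We prove Lemma \ref{Lem:a} in case (III), where $\mu=(n-1)\cot r-\nu\tan r$. We have $-\mu_r\ge n-1$ everywhere, and $-\mu_r\le2(n-1)/\sin^2r$ on $(0,r_*)$. The function
$$\gamma=\frac{2(n-1)}{(\mu\sin r)^2}$$
increases to infinity on $(0,r_*)$, and it is at most $C/n$ on $(0,1]$. Define $r_1$ by $\gamma(r_1)=\gamma_0$, where $\gamma_0$ is a small absolute constant. For large $n$ we have $r_1>1$, and $\mu(r_1)$ is comparable to $\sqrt n$.

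Let $r_0\le r\le r_1$. Then
$$\mu a=\int_0^{y_*}e^{-\Phi(y)}dy,\qquad\Phi(y)=\int_r^{r+y/\mu(r)}\mu,\qquad y_*=\mu(r)(r_*-r).$$
The function $\Phi$ is increasing, and $1-\gamma y\le\Phi'(y)\le1$. In particular $y_*\ge1/\gamma$. Also $y_*\le C\gamma^{-3}$, because $y_*\le2n^3$ for $r\le1$ and $y_*\le\mu^2/(n-1)\le C/\gamma$ for $r\ge1$. Hence
$$1-e^{-1/\gamma}\le\mu a\le\int_0^{1/\gamma}e^{-y+\gamma y^2/2}dy+C\gamma^{-3}e^{-1/(2\gamma)}\le1+C\gamma,$$
with $C$ independent of $\gamma_0$. By \eqref{ader} we may take $\delta=C\gamma$. We fix $\gamma_0$ so that $\delta\le1/200$ and $1/2\le\mu a\le2$. This gives (iii), and also
$$\int_J\gamma^2d\ell\le2\int_{r_0}^{r_1}\gamma^2\mu\,dr\le\frac{C\log n}n+Cn\int_1^{r_1}\frac{|\mu_r|}{\mu^3}\,dr\le C,$$
which proves (i).

Part (ii) for $\ell\in J$ follows from (i) and the monotonicity of $\mu$. For $r<r_0$ we have $a\le1/\mu(r_0)+a(\min J)\le Ca(\min J)$. For $r>r_1$ we have $a\le r_*-r_1\le C/\sqrt n\le Ca(\max J)$. So (ii) holds for all $\ell$.

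Since $(\log\Theta)_{rr}\le-(n-1)$ and $\mu(r_1)\le C\sqrt n$, we have $|X|\le C\Theta(r_1)/\sqrt n$. On $[r_1-2n^{-1/2},r_1]$ we have $\mu\le C\sqrt n$, hence $\Theta\ge\Theta(r_1)/C$. This proves (iv).

\end{document}
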